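\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Si}{\Sigma}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
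\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Higher rank quantum representations]
{Irreducibility and density of higher rank quantum representations
of mapping class groups via Integral TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the irreducible constituents and the closure of the image of the
$\PSU(N)$ quantum representations of mapping class groups of closed surfaces,
for every $N$ and every genus $g\geq 3$, at roots of unity of sufficiently large
prime order. Charge conjugation accounts for the whole commutant, and the image
is dense in the product of the projective unitary groups of its eigenspaces.
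The corresponding statement holds for every simple Lie algebra above an explicit
genus which does not depend on the level. The proof goes through a description
of the reduction of these representations to characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A simple Lie algebra $\fg$ and a root of unity determine a
Witten--Reshetikhin--Turaev TQFT, and with it a projective representation of the
mapping class group of every closed surface. The first questions about such a
representation are how it decomposes and how large its image is. For
$\fg=\mathfrak{sl}_2$ and a root of unity of prime order $p$, both have been
answered. Roberts \cite{Ro} proved irreducibility, and Larsen and Wang \cite{LW}
proved that the $\SO(3)$ representations have dense image in genus at least two.
Extensions to surfaces with boundary are in \cite{GM2,KS,DGS}. Gilmer and
Masbaum \cite{GM2} obtained irreducibility from a finer result: they computed
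the image of the group algebra acting on the lattice of Integral TQFT, and so
found the structure of the representation in characteristic $p$.

These arguments start from the fact that the eigenvalue of a Dehn twist
determines the color of its curve. In rank $\ell\geq2$ this fails badly, since
the number of colors has order $p^\ell$ and a twist has at most $p$ eigenvalues.
Density is known for braid groups in type $A$ \cite{FLW}, and there are general
obstructions to irreducibility \cite{AF,RR}. But for a fixed closed surface of
genus at least two and a fixed Lie algebra of rank at least two, we know of no
earlier determination of the decomposition for infinitely many levels.

In this paper we answer both questions for all large primes. We construct an
invariant lattice and show that its reduction to characteristic $p$ is a Fock
space, on which the Torelli group acts to first order by cubic Hamiltonians.
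These Hamiltonians do not depend on $p$. The problem thereby becomes one about a
single algebra in characteristic zero, which we solve using symplectic geometry.

\section{Statement of the main results}\label{sec.main}

Let $\fg$ be a complex simple Lie algebra of rank $\ell$, let $G$ be its adjoint
group, and let $O$ be the automorphism group of its Dynkin diagram. We use the
same letters for the split forms of $\fg$ and $G$ over other rings. Throughout,
$p$ is a prime which is large in terms of $\fg$, and $\zeta$ is a primitive
$p$-th root of unity.

Let $\cC$ be the modular category obtained from the tilting modules of the
quantum group at $\zeta$ whose weights lie in the root lattice \cite{AP,Le}. Its
simple objects $X_\lambda$ are indexed by the weights of the root lattice in the
fundamental alcove. The twist of $X_\lambda$ is
$\zeta^{(\lambda,\lambda+2\rho)/2}$, where short roots have square length $2$.
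For $\fg=\mathfrak{sl}_N$ and $\zeta=e^{2\pi i/p}$, this gives the unitary
$\PSU(N)$-TQFT at level $p-N$. The $\SU(N)$-TQFT at that level is its tensor
product with an abelian theory.

Let $\Si$ be a closed oriented surface of genus $g$, and $\Gamma_\Si$ its
mapping class group. We write $V=V_p(\Si)$ for the complex TQFT vector space.
The projective action of $\Gamma_\Si$ on $V$ is defined over $\BQ(\zeta)$. The
group $O$ acts on $\cC$ by ribbon automorphisms, so it acts on $V$ and commutes
with $\Gamma_\Si$. Thus
\begin{equation}\label{decomp}
V=\bigoplus_{\chi} V_\chi\otimes\chi~,
\end{equation}
where $\chi$ runs through the irreducible representations of $O$.

\begin{de}
Put $b(\fg)=0$ if $\fg$ has type $A$. In the other types, let $b(\fg)$ be the
number of positive roots.
\end{de}

\begin{thm}\label{dense}
Let $g\geq b(\fg)+3$. For all sufficiently large primes $p$, every $V_\chi$ is
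non-zero, and the image of $\Gamma_\Si$ is Zariski dense in
$\prod_\chi\PGL(V_\chi)$. The same holds for the Torelli group. In particular,
the $V_\chi$ are irreducible and pairwise non-isomorphic.
\end{thm}

\begin{cor}\label{sun}
Let $N\geq3$ and $g\geq3$, and let $p$ be a sufficiently large prime. The
$\PSU(N)$ representation of $\Gamma_\Si$ at level $p-N$ has exactly two
irreducible summands, the eigenspaces $V_\pm$ of charge conjugation. The images
of $\Gamma_\Si$ and of the Torelli group are dense in
$\PU(V_+)\times\PU(V_-)$.
\end{cor}

Let $\tau_p$ be the corresponding invariant of $3$-manifolds, with
$\tau_p(S^3)=1$, and put $D=\tau_p(S^1\times S^2)$. Unitarity gives
$|\tau_p(M)|\leq D^g$ when $M$ has Heegaard genus at most $g$.

\begin{cor}\label{values}
In the situation of Corollary~\ref{sun}, the values of $|\tau_p|$ on integral
homology spheres of Heegaard genus at most $g$ are dense in $[0,D^g]$.
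\end{cor}

We next describe the modular representation which underlies the proof. Let
$\Ver_p(G)$ be the category of tilting $G$-modules over $\BF_p$ modulo
negligible morphisms \cite{GeM}. It is a semisimple symmetric tensor category.
Form the symmetric algebra
$$F=\Sym(\fg^{\oplus g})\qquad\text{in }\Ver_p(G)~.$$
It vanishes in high degrees. Let $H=H_1(\Si)$, with coefficients given by the
context, and let $a_1,b_1,\dots,a_g,b_g$ be a symplectic basis. We let
$\fg\otimes a_i$ act on $F$ by multiplication by the $i$-th copy of $\fg$. We
let $\fg\otimes b_i$ act by differentiation in that copy, using an invariant
form $B$ to identify $\fg$ with its dual. These are the \emph{Heisenberg
operators}.

\begin{thm}\label{weil}
Let $p$ be large in terms of $\fg$, and let $R=\BZ_p[\zeta,\varpi]$, where
$\varpi^2=\zeta-1$. In every genus $g\geq1$, the quantum representation has an
invariant $R$-lattice whose reduction modulo $\varpi$ is
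$$\bar V=\Hom_{\Ver_p(G)}(\mathbf 1,F)~.$$
The projective action on $\bar V$ factors through $\Sp(2g,\BF_p)$. It is induced
by the Weil representation, that is, by the unique projective action on $F$
which transforms the Heisenberg operators by the standard action on $H$.
\end{thm}

Theorem~\ref{dense} rests on the following statement.

\begin{thm}\label{key}
Let $\ell\geq2$ and $g\geq b(\fg)+3$. For all sufficiently large primes $p$:
\begin{itemize}
\item[(i)] $\dim\End_{\Gamma_\Si}(V\otimes V)\leq 2|O|^2$;
\item[(ii)] for every $\chi$, one has $\dim V_\chi\geq2$, and the Torelli group
has infinite image in $\PGL(V_\chi)$.
\end{itemize}
\end{thm}

We deduce Theorem~\ref{dense} and its corollaries in \S\ref{sec.ded}.
Theorem~\ref{weil} is proved in \S\ref{sec.lat}, and Theorem~\ref{key} in
\S\ref{sec.weyl}--\ref{sec.key}.

\begin{rems}{\em
(1) Invariant lattices for general $\fg$ were first obtained by Chen and Le
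\cite{CL}. Our lattice is made by dividing an augmentation ideal by $\varpi$.
This rescaling is modelled on the $v$-colored links of \cite{GM1,GM2}, and on
the core subalgebras of Habiro and Le \cite{HL}.

(2) The appearance of a Weyl algebra, with the Torelli group acting through
cubic elements, is familiar from perturbative invariants. It occurs in the
weight systems of Habiro and Massuyeau \cite{HM}. Here we need an exact
statement at a root of unity, valid on the whole space $\bar V$.

(3) For $\fg=\mathfrak{sl}_2$ and $g\geq3$, the reduction has two irreducible
factors \cite{GM2}, whose highest weights were found in \cite{GM3}. By the
Brauer--Nesbitt theorem, they are the parts of even and odd degree of $\bar V$.
}\end{rems}

\section{Proof of Theorem~\ref{dense} and its corollaries}\label{sec.ded}

We use two known results. Quantum representations are completely reducible
\cite{Go}; in type $A$ this also follows from unitarity. Secondly, we have
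Larsen's alternative \cite{Ka}: if $\mathcal G\subset\GL(U)$ is reductive,
$\dim U\geq2$, and $\dim\End_{\mathcal G}(U\otimes U)=2$, then $\mathcal G$
either contains $\SL(U)$ or is finite modulo scalars.

\begin{proof}[Proof of Theorem~\ref{dense} assuming Theorem~\ref{key}]
The case $\ell=1$ is in \cite{LW}, so let $\ell\geq2$. Let $\mathcal G$ be the
Zariski closure of the group generated by the mapping classes and the scalars.
It is a reductive subgroup of $\mathcal G'=\prod_\chi\GL(V_\chi)$. Since all
$V_\chi$ have dimension at least two, decomposing the tensor square of
(\ref{decomp}) gives
$$\dim\End_{\mathcal G'}(V\otimes V)
=2\Big(\sum_\chi(\dim\chi)^2\Big)^2=2|O|^2~.$$
By (i), the groups $\mathcal G$ and $\mathcal G'$ have the same invariants in
$\End(V)\otimes\End(V)$.

Apply this to $\End(V_\chi)\otimes\End(V_\chi)$. Larsen's alternative and (ii)
show that $\mathcal G$ maps onto each $\PGL(V_\chi)$. If it did not map onto the
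product, then by Goursat's lemma two factors $\chi\neq\chi'$ would be identified
by an isomorphism. Their adjoint representations would be isomorphic as
$\mathcal G$-modules. This would give an invariant in
$\End(V_\chi)\otimes\End(V_{\chi'})$ which is not $\mathcal G'$-invariant.

Finally, the closure of the Torelli group is a normal subgroup of
$\prod_\chi\PGL(V_\chi)$ which projects non-trivially to every factor. It is
therefore the whole group.
\end{proof}

A subgroup of a compact Lie group which is Zariski dense in the complexification
is dense. This gives Corollary~\ref{sun}. For Corollary~\ref{values}, let
$v\in V_+$ be the unit vector defined by the empty handlebody. The manifold with
Heegaard gluing map $f$ has $|\tau_p|=D^g|\langle v,fv\rangle|$. Now take for
$f$ a gluing map for $S^3$, composed with an arbitrary element of the Torelli
group.

\section{The lattice and its reduction}\label{sec.lat}

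\subsection{The category over $R$}\label{cat}

The ring $R$ is a complete discrete valuation ring with uniformizer $\varpi$ and
residue field $\BF_p$. Let $K$ be its fraction field. Tilting $G$-modules over
$\BF_p$, and their morphisms, lift to the quantum group over $R$ \cite{An}. Take
the category of these lifts, and divide by the morphisms which factor through
sums of indecomposables with highest weights outside the fundamental alcove.
Those indecomposables are negligible over both $\BF_p$ and $K$, because on
either side the multiplicity of an alcove module in a tilting module is the same
alternating sum of Weyl multiplicities \cite{AP,GeM}.

The quotient is a ribbon category $\cC_R$. Its objects are the finite sums of
the $X_\lambda$, and $\Hom(X_\lambda,X_\mu)=\delta_{\lambda\mu}R$. Over $K$ it
becomes $\cC$, and modulo $\varpi$ it becomes $\Ver_p(G)$. A bar will denote
reduction modulo $\varpi$. The product formula for the $R$-matrix shows that the
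double braiding satisfies
\begin{equation}\label{braid}
c_{Y,X}\,c_{X,Y}\equiv \id+\varpi^2\,\Omega \pmod{\varpi^3}~,
\end{equation}
where $\Omega\in\fg\otimes\fg$ is the Casimir tensor.

We need one more functor. Restrict a $G$-module over $\BF_p$ to the cyclic group
generated by a regular unipotent element, and discard the free summands. This is
an additive symmetric monoidal functor $\Phi$ to the Verlinde category $\Ver_p$,
whose simple objects $L_1,\dots,L_{p-1}$ are the Jordan blocks. It kills
negligible tilting modules, and so induces a faithful tensor functor
$\Ver_p(G)\to\Ver_p$ (see \cite{Os}).

\begin{lem}\label{ver}
The following hold in $\Ver_p(G)$.
\begin{itemize}
\item[(a)] Every simple object is a summand of a tensor power of $\fg$.
\item[(b)] $\Sym(\fg)$ vanishes in degrees $\geq\ell p$, and the Hopf pairing on
$\Sym(\fg)$ which extends $B$ is non-degenerate.
\end{itemize}
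\end{lem}

\begin{proof}
The dominant weights in the root lattice form a finitely generated monoid. In
characteristic zero, each generator $\nu$ is the highest weight of a summand of
some $\fg^{\otimes n}$. The same is then true for large $p$. If $\lambda$ lies
in the alcove and $\lambda-\nu$ is dominant, then $X_\lambda$ is a summand of
$X_{\lambda-\nu}\otimes X_\nu$. This proves (a) by induction.

We have $\Phi(\fg)=\bigoplus L_{2e+1}$, where $e$ runs through the exponents of
$\fg$. For $2\leq m\leq p-1$, one has $\Sym^n L_m=0$ when $n>p-m$ \cite{EOV}.
So $\Sym(L_m)$ is concentrated in degrees less than $p$, where its pairing with
$\Sym(L_m^*)$ is non-degenerate. Taking the tensor product over the exponents
gives (b).
\end{proof}

\subsection{A self-dual Hopf order}

Let $L=\bigoplus_\lambda X_\lambda^*\otimes X_\lambda$ be the coend of $\cC_R$.
It is a Hopf algebra in $\cC_R$, with product $m$, coproduct $\Delta$ and counit
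$\varepsilon$. The double braiding defines a Hopf pairing $\omega$ on $L$, which
is non-degenerate over $K$ \cite{Ly,KL}. Put $I=\ker\varepsilon$. We sometimes
write identities between morphisms in terms of elements.

\begin{lem}\label{cot}
The action of $\fg$ on the objects of $\Ver_p(G)$ induces an isomorphism
$\bar I/\bar I^2\cong\fg^*$.
\end{lem}

\begin{proof}
By the universal property of $\bar L$, a morphism $\bar I/\bar I^2\to Y^*$ is a
natural family $\delta_X\colon Y\otimes X\to X$ which obeys the Leibniz rule on
tensor products. We must show that $\delta$ comes from a unique morphism
$Y\to\fg$.

By naturality, $\delta_\fg$ is a derivation of the bracket. The Killing form is
non-degenerate, so there is a unique morphism $Y\to\fg$ after subtracting which
we have $\Tr(\delta_\fg\circ\ad y)=0$ for all $y$. Then
$$\Tr\big(\ad(\delta_\fg y)\ad z\big)=\Tr\big([\delta_\fg,\ad y]\ad z\big)
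=\Tr\big(\delta_\fg\ad[y,z]\big)=0~,$$
so $\delta_\fg=0$. By Lemma~\ref{ver}(a), $\delta=0$.
\end{proof}

\begin{de}
Let $J=\varpi^{-1}I$, and let $\Lambda\subset L\otimes K$ be the $R$-subalgebra
generated by $J$.
\end{de}

\begin{prop}\label{order}
$\Lambda$ is a lattice and a Hopf subalgebra, and $\omega$ is unimodular on it.
One has $\bar\Lambda=\Sym(\fg)$, with $\fg$ primitive, and $\bar\omega$ is the
Hopf pairing which extends a non-zero invariant form on $\fg$.
\end{prop}

\begin{proof}
By (\ref{braid}), $\omega\equiv\varepsilon\otimes\varepsilon\pmod{\varpi^2}$.
Since $\omega$ is a Hopf pairing, it follows that $\omega(I^a,I^b)$ is divisible
by $\varpi^{2\max(a,b)}$. So $\omega$ is integral on $\Lambda$. Hence $\Lambda$
lies between $L$ and its dual lattice, and is a lattice. The antipode preserves
$J$, and
\begin{equation}\label{cop}
\Delta x-x\otimes1-1\otimes x\in\varpi\,J\otimes J\qquad(x\in J)~.
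\end{equation}
Thus $\Lambda$ is a Hopf subalgebra, and $J$ becomes primitive modulo $\varpi$.

By (\ref{braid}) again, $L$ is commutative modulo $\varpi^2$. Commutators of
elements of $I$ therefore lie in $\varpi^2I$, and commutators of elements of $J$
lie in $\varpi J$. So $\bar\Lambda$ is commutative. The map $I\to\bar\Lambda$
given by $\varpi^{-1}$ kills $\varpi I$ and $I^2$. By Lemma~\ref{cot}, we obtain
a surjection of Hopf algebras $\Sym(\fg^*)\to\bar\Lambda$.

The pull-back of $\bar\omega$ is a Hopf pairing, and (\ref{braid}) shows that it
equals $\pm\Omega$ on $\fg^*$. It is non-degenerate by Lemma~\ref{ver}(b). So
the surjection is an isomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{weil}}

Over $K$, the TQFT vector space is $\Hom(\mathbf 1,L^{\otimes g})$. The action
on it is induced by a projective action on $L^{\otimes g}$ of the mapping class
group of $\Si$ minus a disk. That action is generated by the following operators
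\cite{Ly,KL}.
\begin{itemize}
\item On each factor, the twist $T=(\id\otimes\tau)\Delta$ about the meridian.
Here $\tau\colon L\to\mathbf 1$ is defined by the ribbon twist.
\item On each factor, the Fourier transform $\mathcal F$, which pairs the
argument, by $\omega$, with one leg of the coproduct of an integral.
\item On adjacent factors,
$Q=(\id\otimes\omega\otimes\id)(\Delta\otimes\Delta)$. The twist about the
curve joining the two handles is $(T\otimes T)Q$.
\end{itemize}
The conventions for inverses and antipodes in these formulas affect only the
signs below.

The operator $Q$ preserves $\Lambda\otimes\Lambda$, by Proposition~\ref{order}.
If we take a generator of the integrals of $\Lambda$, then $\mathcal F$ is an
automorphism of $\Lambda$, because $\omega$ is unimodular. The ribbon identity
expresses $\tau\circ m$ as the convolution of $\tau\otimes\tau$ with
$\omega^{\pm1}$. Moreover $\tau\equiv\varepsilon\pmod{\varpi^2}$ on $L$, so
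$\tau$ is divisible by $\varpi$ on $J$. Induction on the subcoalgebras
$(\mathbf 1+J)^n$ shows that $\tau$ is integral on $\Lambda$. The same arguments
apply to the inverses. Thus $\Hom(\mathbf 1,\Lambda^{\otimes g})$ is an
invariant lattice, and its reduction is $\bar V$. It is also preserved by $O$.

Write $x_i$ and $\partial_i$ for the Heisenberg operators on
$F=\bar\Lambda^{\otimes g}$. Modulo $\varpi$, the ribbon identity gives
$\bar\tau\circ x=\pm\bar\tau\circ\partial$. Hence conjugation by $\bar T$ sends
$x_i$ to $x_i\pm\partial_i$ and fixes $\partial_i$. The Fourier transform
exchanges $x_i$ and $\partial_i$, up to sign. Conjugation by $\bar Q$ fixes the
derivatives, and sends $x_i$ to $x_i\pm\partial_{i+1}$ and $x_{i+1}$ to
$x_{i+1}\pm\partial_i$. So the Lickorish twists act on the Heisenberg operators
by the transvections along $a_i$, $b_i$ and $b_i\pm b_{i+1}$. This is their
action on homology.

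For a finite Hopf algebra, multiplications together with the action of the dual
algebra give all endomorphisms. In our case, this says that the action map
\begin{equation}\label{onto}
\bigoplus_{n\leq 2g\ell p}(\fg\otimes H)^{\otimes n}\longrightarrow F\otimes F^*
\end{equation}
is an epimorphism. An automorphism of $F$ which commutes with the Heisenberg
operators is therefore a scalar. This proves the theorem. \qed

\subsection{The Torelli group to first order}

Assume from now on that $g\geq3$. We regard $\fg\otimes H$ as the space of
linear functions on $\Hom(H,\fg)$. A trivector $\eta=c\wedge c'\wedge c''$
defines the invariant cubic function
\begin{equation}\label{cubic}
r_\eta(w)=B\big(w(c),[w(c'),w(c'')]\big),\qquad w\in\Hom(H,\fg)~.
\end{equation}
Let $\hat r_\eta$ be the same expression in the Heisenberg operators. Their
order does not matter, because the structure tensor of $\fg$ is alternating.

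\begin{prop}\label{johnson}
There are elements of the Torelli group which act on the lattice as
$\id+\varpi\,\hat r_\eta \pmod{\varpi^2}$, and whose trivectors $\eta$ span the
primitive part of $\bigwedge^3H$.
\end{prop}

\begin{proof}
The operator $N_{12}=(\id\otimes m)(\Delta\otimes\id)$ on the first two factors
is the action of a handle slide; see the topological description of $m$ and
$\Delta$ in \cite{KL}. Let $N_{13}$ be its conjugate by the braiding of the
second and third handles. The actions of these two slides on $H$ commute.

Work modulo $\varpi^2$, where the braiding is symmetric. In Sweedler's notation,
\begin{align*}
N_{12}N_{13}(x\otimes y\otimes z)&=x_{(1)}\otimes x_{(2)}y\otimes x_{(3)}z~,\\
N_{13}N_{12}(x\otimes y\otimes z)&=x_{(1)}\otimes x_{(3)}y\otimes x_{(2)}z~.
\end{align*}
The maps $\Delta$ and $\Delta^{op}$ are algebra morphisms which agree modulo
$\varpi$. So $(\Delta-\Delta^{op})/\varpi$ is a derivation along $\bar\Delta$.
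By (\ref{cop}), its value on the generators is the cobracket of
$\bar I/\bar I^2$, which is dual to the bracket of $\fg$. It follows that
$$N_{12}N_{13}\equiv(\id\pm\varpi\,\xi)\,N_{13}N_{12}\pmod{\varpi^2}~,$$
where $\xi$ is the derivation of $F$ which sends $x_1$ to $[x_2,x_3]$ and kills
the other $x_i$. Up to a non-zero scalar, $\xi=\hat r_\eta$ with
$\eta=b_1\wedge a_2\wedge a_3$. Now conjugate the commutator of the two slides
by arbitrary mapping classes. By Theorem~\ref{weil}, this replaces $\eta$ by its
$\Sp(2g,\BZ)$-orbit, which spans the primitive trivectors for large $p$.
\end{proof}

\section{An algebra which acts for all large primes}\label{sec.weyl}

Over $\BQ$, let $W$ be the Weyl algebra of the symplectic space $\fg\otimes H$,
filtered by degree. The moment map for the action of $G$ on $\Hom(H,\fg)$ is
$$\mu(w)=\sum_i[w(a_i),w(b_i)]~.$$
Let $\hat\mu\colon\fg\to W$ be its quantization, and put
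$$S=\big(W/W\hat\mu(\fg)\big)^G,\qquad X=\mu^{-1}(0)/\!/G,\qquad
d=(g-1)\dim\fg~.$$
The scheme $\mu^{-1}(0)$ is a reduced and irreducible complete intersection
\cite{HSS}. Consequently $\gr S=\BQ[X]$, and $X$ is an irreducible Poisson
variety of dimension $2d$. The groups $\Sp(H)$ and $O$ act on $S$ and on $X$.

If $\eta$ is a multiple of $\sum a_i\wedge b_i$, then $\hat r_\eta$ is zero in
$S$. So nothing is lost by using only primitive trivectors.

The algebra $W^G$ is Noetherian, and $S$ is its quotient by a finitely generated
ideal. Choosing generators of this ideal gives a form of $S$ over some ring
$\BZ[1/n]$. We write $S_p$ for its reduction modulo $p$. We shall enlarge $n$
finitely many times.

\begin{lem}\label{acts}
For large $p$, the Heisenberg operators define an action of $S_p$ on $\bar V$.
The elements of degree at most $2g\ell p$ map onto $\End(\bar V)$.
\end{lem}

\begin{proof}
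Let $\mathcal T$ be the algebra of $G$-invariants in the tensor algebra of
$\fg\otimes H$ over $\BF_p$. It acts on $F$. Since $\Ver_p(G)$ is semisimple,
and its morphisms lift to tilting modules, (\ref{onto}) shows that the part of
$\mathcal T$ of degree at most $2g\ell p$ maps onto $\End(F)$. It therefore maps
onto $\End(\bar V)$.

We claim that this action factors through the image of $\mathcal T$ in the Weyl
algebra over $\BF_p$. Let $P$ be the ordinary symmetric algebra of
$\fg^{\oplus g}$, which is a module over the Weyl algebra. The identity in
degree one extends to an algebra morphism $\Phi(F)\to\Phi(P)$, which commutes
with the Heisenberg operators. It is non-zero, and $\Phi(F)$ is simple under
these operators by (\ref{onto}). So it is injective. An element of $\mathcal T$
which acts by zero on $P$ thus acts by zero on $\Phi(F)$, and hence on $F$.

By normal ordering, the Weyl algebra is isomorphic to $\Sym(\fg\otimes H)$ as a
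filtered $G$-module. For large $p$, this module has a good filtration
\cite{AJ,Ma}, so its invariants commute with reduction modulo $p$. The
invariants over $\BZ[1/n]$ are finitely generated \cite{Se}. After enlarging
$n$, the generators are images of invariant tensors. Hence the image of
$\mathcal T$ is the reduction of $W^G$, and an invariant tensor of degree at
most $k$ gives an element of degree at most $k$.

Finally, each of the chosen generators of the kernel of $W^G\to S$ is the image
of an invariant of $W\otimes\fg$. It kills $\bar V$, because $\hat\mu$ gives the
natural action of $\fg$ on $F$.
\end{proof}

Put $\bS=S\otimes S$ and $E=\End(\bar V\otimes\bar V)$. By Lemma~\ref{acts}, $E$
is a simple $\bS_p$-bimodule. A finitely generated $\bS$-bimodule $M$ has a
characteristic variety in $X^4$, namely the support of $\gr M$ for a good
filtration. We call $M$ \emph{small} if this variety has dimension less than
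$4d$.

We choose forms over $\BZ[1/n]$ for the finitely many bimodules which will
occur. By generic freeness, we may assume that their associated graded modules
are free over $\BZ[1/n]$. Reduction modulo $p$ then preserves their Hilbert
functions, and the exact sequences which relate them.

\begin{lem}\label{small}
If $M$ is small, then $\Hom(M_p,E)=0$ for large $p$.
\end{lem}

\begin{proof}
A non-zero bimodule map is non-zero on one of the generators. By
Lemma~\ref{acts}, it maps a filtered piece of degree $O(p)$ onto $E$. That piece
has dimension $O(p^{4d-1})$.

On the other hand, for $\zeta=e^{2\pi i/p}$ all the terms of the Verlinde
formula are positive. The term of the trivial color gives
$$\dim V\ \geq\
\Big(p^{\ell}\prod_{\alpha>0}|1-\zeta^{(\alpha,\rho)}|^{-2}\Big)^{g-1}
\ \geq\ c\,p^{d}~,$$
with $c>0$ independent of $p$. So $\dim E\geq c^4p^{4d}$.
\end{proof}

\section{Coisotropic subvarieties invariant under the cubic Hamiltonians}
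\label{sec.geo}

In this section we work over $\BC$, and no prime is involved. We assume that
$\ell\geq2$ and $g\geq b(\fg)+3$.

Give $\fg^4$ the form $(B,B,-B,-B)$. Then $X^4$ is the Hamiltonian reduction of
$\Hom(H,\fg^4)$. Let $\fl\subset\BC[X^4]$ be the Lie algebra generated, under
the Poisson bracket, by the cubic functions (\ref{cubic}) of $\fg^4$. These are
the functions
$$r_\eta(v_1)+r_\eta(v_2)-r_\eta(v_3)-r_\eta(v_4)~.$$
Let $\Theta\subset X^4$ be the zero scheme of $\fl$.

The group $O\wr\BZ/2$, of order $2|O|^2$, acts on $X^2$. The action is faithful,
since a generic point of $\mu^{-1}(0)$ generates $\fg$ and so is fixed by no
non-trivial automorphism. The graphs of its elements are $2|O|^2$ distinct
irreducible subvarieties of $\Theta$, of dimension $4d$. We call them \emph{the
graphs}. A subvariety is \emph{coisotropic} if its ideal is closed under the
Poisson bracket.

\begin{prop}\label{geo}
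{\em (a)} An irreducible, coisotropic, $\Sp(H)$-invariant closed subvariety of
$X^4$ which lies in $\Theta$ is either a graph or has dimension less than $4d$.

{\em (b)} Each graph is an irreducible component of $\Theta$, along which
$\Theta$ is generically reduced.
\end{prop}

\subsection{Elementary moves}

Let $u$ be a Lie polynomial in $a_2,\dots,a_g$ without linear term, and let
$c\in\langle a_2,\dots,a_g\rangle^\perp$. Put
$r_{c,u}(w)=B\big(w(c),w(u)\big)$. We claim that
\begin{equation}\label{trees}
r_{c,u}\in\fl~.
\end{equation}
If $u$ has degree two, this is the definition. For $j\geq2$, the Poisson bracket
with the cubic function of $a_1\wedge b_1\wedge a_j$ kills
$w(a_2),\dots,w(a_g)$, and sends $w(b_1)$ to $\pm[w(a_j),w(b_1)]$. It therefore
sends $r_{b_1,u}$ to $\pm r_{b_1,[a_j,u]}$. This proves (\ref{trees}) for
$c=b_1$. The general case follows by applying the stabilizer of
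$a_2,\dots,a_g$ in $\Sp(H)$.

The Hamiltonian flow of $r_{b_1,u}$ is polynomial. It fixes
$w(a_2),\dots,w(a_g)$ and $w(b_1)$, it modifies the other $w(b_j)$, and it acts
by
\begin{equation}\label{move}
w(a_1)\longmapsto w(a_1)+t\,w(u)~.
\end{equation}
For linear $u$, such a flow belongs to $\Sp(H)$. These \emph{moves} are given by
the same substitutions in every Lie algebra.

Let $\fm$ be a reductive Lie algebra. We call a closed irreducible subvariety of
$\Hom(H,\fm)$ \emph{admissible} if it lies in $\mu^{-1}(0)$, and is invariant
under $\Sp(H)$, under inner automorphisms, and under the moves.

\subsection{One simple factor}

Let $\fs$ be a simple Lie algebra. We call $w\in\Hom(H,\fs)$ \emph{stable} if
$w(H)$ lies in no proper parabolic subalgebra, and is fixed pointwise by no
non-trivial inner automorphism.

\begin{lem}\label{one}
Let $g\geq b(\fs)+3$. Let $Y\subset\Hom(H,\fs)$ be admissible and coisotropic,
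and suppose that its generic point $w$ is stable. Then $w(a_2)$ and $w(a_3)$
generate $\fs$.
\end{lem}

\begin{proof}
Let $Z\subset\fs$ be the closure of $\{w(a)\mid w\in Y\}$, where $0\neq a\in H$.
It is an irreducible cone, invariant under conjugation and independent of $a$.
If $f$ and $f'$ vanish on $Z$, then
$$\{f(w(a)),f'(w(a'))\}
=\langle a,a'\rangle\,B\big(\nabla f(w(a)),\nabla f'(w(a'))\big)$$
vanishes on $Y$. Dividing by $\langle a,a'\rangle$ and letting $a'$ tend to $a$,
we find that
\begin{equation}\label{iso}
(T_xZ)^\perp\text{ is isotropic for $B$ at every smooth point $x$ of $Z$.}
\end{equation}

\emph{Step 1: the maximal parabolics containing a generic $x\in Z$ form a
variety of dimension at most $b(\fs)$.} Outside type $A$ this is clear, since
$b(\fs)$ is the dimension of the flag variety. Let $\fs=\mathfrak{sl}_n$, and
let $x=x_s+x_n$ be the Jordan decomposition. Near $x$, all the points of $Z$
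have the same Jordan type. So $T_xZ$ lies in the sum of $[\fs,x]$ and the center
of the centralizer of $x_s$. Suppose that two Jordan blocks of $x$ have the same
eigenvalue. Take a non-zero traceless matrix which acts by rational scalars on
these two blocks, and by zero on the others. It is orthogonal to $T_xZ$ and is
not isotropic, contrary to (\ref{iso}). Hence $x$ is regular, and has only
finitely many invariant subspaces.

\emph{Step 2: for generic $w$, no proper parabolic contains
$w(a_2),\dots,w(a_g)$.} Fix a generic $w$. For an isotropic subspace
$A\subset H$, let $\cP(A)$ be the projective variety of maximal parabolics
containing $w(A)$. Let $d_j$ be its dimension for generic $A$ of dimension $j$.
If the claim fails, then by $\Sp(H)$-invariance
$$b(\fs)\geq d_1\geq\dots\geq d_{g-1}\geq0~.$$
So $d_j=d_{j+1}$ for some $j\leq g-2$.

Let $A$ be generic of dimension $j$. For generic $c\in A^\perp$, the variety
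$\cP(A+\BC c)$ contains one of the finitely many $d_j$-dimensional components of
$\cP(A)$. Hence one such component $\mathcal Q(A)$ consists of parabolics which
contain $w(A^\perp)$.

Now fix a generic $A'$ of dimension $j$. Let $A$ vary in the irreducible family
of $j$-planes which lie in a common Lagrangian with $A'$. For generic $A$ in
this family, $\mathcal Q(A)$ is a component of $\cP(A')$, because
$A'\subset A^\perp$. The same component occurs for a Zariski dense set of $A$.
These subspaces $A$ have zero intersection, so the $A^\perp$ span $H$. We have
found a proper parabolic containing $w(H)$, contrary to stability.

\emph{Step 3: $Z=\fs$.} Let $\fh$ be the subalgebra generated by
$w(a_2),\dots,w(a_g)$, for generic $w$. It lies in no proper parabolic, so it is
semisimple. By (\ref{move}), $Z$ contains $w(a_1)+\fh$. As $Z$ is a closed cone,
it contains $\fh$. Conversely $w(a_2)\in\fh$, and there are only finitely many
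conjugacy classes of semisimple subalgebras. So $Z$ is the closure of the union
of the conjugates of a Cartan subalgebra $\mathfrak a$ of one such $\fh$.

At a generic $x\in\mathfrak a$, we have $T_xZ=\mathfrak a\oplus[\fs,x]$. The
form $B$ is non-degenerate on this space, and hence on its orthogonal
complement. By (\ref{iso}), the complement is zero.

\emph{Step 4.} By Step 3, we may assume that $x=w(a_2)$ lies in a Cartan
subalgebra $\mathfrak t$, and that the roots take distinct non-zero values on
$x$. Let $\mathfrak k$ be the subalgebra generated by those root spaces in which
some element of $w(a_2^\perp)$ has a non-zero component. The equation $\mu(w)=0$
gives $[x,w(b_2)]\in\mathfrak t+\mathfrak k$. Hence
$w(H)\subset\mathfrak t+\mathfrak k$.

By the theorem of Borel and de Siebenthal, a proper subalgebra containing
$\mathfrak t$ lies in a proper parabolic or is fixed by a non-trivial inner
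automorphism. So $\mathfrak t+\mathfrak k=\fs$. Then $\mathfrak k$ is an ideal,
and $\mathfrak k=\fs$. For generic $c\in a_2^\perp$, polynomials in $\ad x$
applied to $w(c)$ give all the root spaces which generate $\mathfrak k$. Thus
$x$ and $w(c)$ generate $\fs$. An element of $\Sp(H)$ takes $(a_2,c)$ to
$(a_2,a_3)$, and generating $\fs$ is an open condition.
\end{proof}

\subsection{Several simple factors}

\begin{lem}\label{match}
Let $\fs_1,\dots,\fs_k$ be simple, with Killing forms $B_j$. Give their sum the
form $\sum\kappa_jB_j$, where all $\kappa_j\neq0$. Let
$Y\subset\Hom(H,\bigoplus\fs_j)$ be admissible, and suppose that all the
$r_{c,u}$ vanish on $Y$. Suppose that, for generic $w=(w_j)\in Y$, each $\fs_j$
is generated by $w_j(a_2)$ and $w_j(a_3)$.

Then the indices can be partitioned into classes, on each of which
$\sum\kappa_j=0$, such that for generic $w$ the $w_j$ in one class correspond to
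each other under isomorphisms of the $\fs_j$.
\end{lem}

\begin{proof}
Put $i$ and $j$ in the same class if, for generic $w$, an isomorphism
$\fs_i\to\fs_j$ matches $w_i$ with $w_j$ on $a_2$ and $a_3$. By
$\Sp(H)$-invariance, we then have $B_i(w_i(a),w_i(a))=B_j(w_j(a),w_j(a))$ on
$Y$, for all $a\in H$. Identify the two algebras by this isomorphism, and apply
the moves (\ref{move}) with $u$ a polynomial in $a_2$ and $a_3$. We get
$$B_j\big(w_i(a_1)+y,\,w_i(a_1)+y\big)=B_j\big(w_j(a_1)+y,\,w_j(a_1)+y\big)$$
for every $y\in\fs_j$. Hence $w_i(a_1)=w_j(a_1)$.

Here $a_1$ can be replaced by a generic vector of
$\langle a_2,a_3\rangle^\perp$, so $w_i$ and $w_j$ agree on that subspace. The
pairs $(a_1,a_3)$ and $(a_1,a_2)$ also generate, and are matched by the same
isomorphism. So $w_i$ and $w_j$ agree on their orthogonal complements as well,
and hence on $H$.

Choose one index in each class. By Goursat's lemma, the values of $w$ on $a_2$
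and $a_3$ generate the sum of the chosen algebras. So we can find a Lie
polynomial $u$ in $a_2$ and $a_3$, without linear term, which takes any
prescribed value on one class and is zero on the others. The equation
$r_{a_2,u}(w)=0$ then gives $\sum\kappa_j=0$ on that class.
\end{proof}

\subsection{Proof of Proposition~\ref{geo}}

Let $\cY$ be a subvariety as in (a). The closed orbits over its generic points
have stabilizers conjugate to a fixed reductive subgroup
$C=C_1\times\dots\times C_4$ of $G^4$. Put $\fm_i=\fg^{C_i}$ and
$\fm=\bigoplus\fm_i$. These algebras are reductive, and the form is
non-degenerate on them. Write $\fm_i=\fz_i\oplus\fm_i'$, where $\fz_i$ is the
center and $\fm_i'$ is semisimple.

Every simple factor $\fs$ of $\fm$ has $b(\fs)\leq b(\fg)$. Indeed, it has no
more positive roots than $\fg$. And if $\fg=\mathfrak{sl}_N$, then $\fm_i$ is
the traceless part of a double commutant, so its simple factors have type $A$.

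Let $\mathcal U\subset\Hom(H,\fm)$ be the set of points with $\mu=0$, with
closed $G^4$-orbit, and with stabilizer exactly $C$. The components of such a
point in the simple factors of $\fm$ are stable. For otherwise the point itself,
or a limit of it under a one-parameter subgroup, would have a larger stabilizer.
In particular $\mu\colon\Hom(H,\fm)\to[\fm,\fm]$ is a submersion along
$\mathcal U$. Choose a component of the preimage of $\cY$ in $\mathcal U$ which
dominates $\cY$, and let $Y$ be its closure.

We claim that $Y$ is coisotropic. At a point fixed by $C$, the gradient of a
$G^4$-invariant function is fixed by $C$. So the restriction of invariant
functions to $\Hom(H,\fm)$ preserves Poisson brackets. By Luna's slice theorem
\cite{Lu}, $\mathcal U$ maps submersively onto the stratum of $X^4$ of type $C$.
Hence, at a generic point, the conormal space of $Y$ is spanned by the
differentials of the components of $\mu$ and of the functions in the ideal of
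$\cY$. The brackets of all these functions vanish on $Y$. This proves the claim.

The functions $r_{c,u}$ vanish on $Y$, by (\ref{trees}). Since $Y$ is
coisotropic, their flows preserve it, and $Y$ is admissible. The closure of its
projection to any sum of simple factors is again admissible and coisotropic. The
centers $\fz_i$ do not contribute to the $r_{c,u}$. So Lemma~\ref{one} applies
to each simple factor, and then Lemma~\ref{match} applies to $[\fm,\fm]$.

Each class has at least two members. A class with Lie algebra $\fs$ contributes
at most $(2g-2)\dim\fs$ parameters modulo inner automorphisms. Therefore
\begin{equation}\label{count}
\dim\cY\leq\sum_{i=1}^4\Big(2g\dim\fz_i+(g-1)\dim\fm_i'\Big)~.
\end{equation}
If $\fm_i=\fg$, the $i$-th term equals $d$. If $\fm_i\neq\fg$, it is less than
$d$. To see this, it suffices, as $g\geq3$, to check that
$$2\dim\fz_i<\dim\fg-\dim\fm_i~.$$
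This is clear if $\fz_i=0$. Otherwise $\fm_i$ lies in the centralizer of
$\fz_i$, a proper Levi subalgebra obtained by deleting $z\geq\dim\fz_i$ simple
roots. Since $\ell\geq2$, at least $z+1$ positive roots lie outside this Levi
subalgebra. Its codimension is thus greater than $2z$.

Suppose now that $\dim\cY\geq4d$. Then all $\fm_i=\fg$, and equality holds in
(\ref{count}). So there are exactly two classes. Each contains one index with
form $B$ and one with form $-B$. Thus $\cY$ lies in a graph, and equals it. This
proves (a).

For (b), note that $\Theta$ is invariant under $\Sp(H)$, and under the moves
because $\fl$ is a Lie algebra. Take a component of $\Theta$ which contains a
graph. At a generic point of the graph, the values of each $v_i$ on $a_2$ and
$a_3$ generate $\fg$. Indeed, this is an open condition, and $\mu$ vanishes when
all the $v_i(b_j)$ do. So the same holds at a generic point of the component.
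Lemma~\ref{match}, applied to the closure of the preimage of this open set,
shows that the component is the graph.

The elements of $\fl$ have the form $f(v_1,v_2)-f(v_3,v_4)$. Finitely many of
them define $\Theta$. So $\Theta$ is the fiber product with itself of a morphism
$X^2\to\BC^k$. We have just seen that the diagonal is a component, so this
morphism is generically finite onto its image. In characteristic zero, it is
then generically unramified. Hence $\Theta$ is generically reduced along the
diagonal, and by symmetry along every graph. \qed

\section{Proof of Theorem~\ref{key}}\label{sec.key}

\subsection{The commutant}

Let $U\subset\bS$ be the subalgebra generated by the elements
$\hat r_\eta\otimes1+1\otimes\hat r_\eta$, and consider the bimodule
$$M=\bS\otimes_U\bS~.$$
The space $\Hom(M_p,E)$ is the centralizer of these elements in $E$.

The endomorphisms of the tensor square of the lattice which commute with
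$\Gamma_\Si$ form a saturated $R$-submodule. Its reduction therefore embeds in
$E$. By Proposition~\ref{johnson}, the reduction commutes with every
$\hat r_\eta\otimes1+1\otimes\hat r_\eta$. Hence
\begin{equation}\label{semi}
\dim\End_{\Gamma_\Si}(V\otimes V)\leq\dim\Hom(M_p,E)~.
\end{equation}

Filter $M$ using its generator $1\otimes1$. The symbol of a commutator is the
Poisson bracket of the symbols. So $\gr M$ is a quotient of the coordinate ring
of $\Theta$.

The components of the characteristic variety of $M$ are $\Sp(H)$-invariant. They
are coisotropic by Gabber's theorem \cite{Ga}. (Commutators lower the degree by
two. But $\bS$ and $M$ are graded by parity, so the theorem applies to the Rees
construction with a parameter of degree two.) By Proposition~\ref{geo}, each
component is either a graph, occurring with multiplicity at most one, or has
dimension less than $4d$.

An element $\gamma\in O\wr\BZ/2$ acts on $\bS$ and fixes $U$. Let $\bS_\gamma$
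be the bimodule $\bS$ with its right action twisted by $\gamma$. Its
characteristic variety is the corresponding graph. The map
$x\otimes y\mapsto x\,\gamma(y)$ is a surjection $M\to\bS_\gamma$.
Multiplicities are additive in exact sequences, so the kernel of
$$M\longrightarrow\bigoplus_\gamma\bS_\gamma$$
is small. For the same reason, the image has a filtration with one subquotient
$J_\gamma\subset\bS_\gamma$ for each $\gamma$, and $\bS_\gamma/J_\gamma$ is
small. By Lemma~\ref{small}, for large $p$,
\begin{equation}\label{sum}
\dim\Hom(M_p,E)\leq\sum_\gamma\dim\Hom\big((J_\gamma)_p,E\big)~.
\end{equation}

The element $\gamma$ acts on $\bar V\otimes\bar V$, compatibly with its action
on $\bS_p$. So we may remove the twist, and regard $\mathcal J=(J_\gamma)_p$ as
a two-sided ideal of $\bS_p$. Its image in $E$ is non-zero, by Lemma~\ref{small}
applied to the quotient. Hence some $e\in\mathcal J$ acts as the identity. A
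bimodule map $\varphi\colon\mathcal J\to E$ satisfies
$$\varphi(x)=\varphi(xe)=x\,\varphi(e)\quad\text{and}\quad
\varphi(x)=\varphi(ex)=\varphi(e)\,x~.$$
So $\varphi(e)$ is a scalar, and it determines $\varphi$. Each term of
(\ref{sum}) is therefore at most one. Together with (\ref{semi}), this proves
(i).

\subsection{Elements of infinite order}

The group $O$ acts faithfully on the domain $\BC[\fg^g]^G$. So every $\chi$
occurs in this ring with infinite multiplicity. In any fixed range of degrees,
and for large $p$, all the highest weights involved lie in the alcove. In that
range, $\bar V$ is the reduction of this ring of invariants. In particular
$\dim V_\chi\geq2$ for large $p$.

Consider the non-zero $O$-invariant polynomial
$$f=B\big(x_3,[x_1,[x_1,[x_1,x_2]]]\big)~.$$
For large $p$, multiplication by $f$ is non-zero on each $\bar V_\chi$. It is
also nilpotent, so it is not a scalar. Up to sign, $f$ is obtained from
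$B(x_3,[x_1,x_2])$ by applying twice the cubic operator which sends $x_3$ to
$[x_1,x_3]$. Multiplication by $f$ is thus a linear combination of operators
$[\hat r_\eta,[\hat r_{\eta'},\hat r_{\eta''}]]$, with trivectors as in
Proposition~\ref{johnson}.

Given $\chi$, one of these operators, say $\xi$, is not a scalar on
$\bar V_\chi$. The corresponding iterated commutator in the Torelli group acts
as $\id+\varpi^3\xi$ modulo $\varpi^4$. Its action on $\End(V_\chi)$ by
conjugation is non-trivial, and is congruent to the identity modulo $\varpi^3$.
But if $\theta\neq1$ is a root of unity, the valuation of $\theta-1$ is at most
that of $\zeta-1=\varpi^2$. So this element has infinite order in
$\PGL(V_\chi)$. This proves (ii). \qed

\section{Further comments}

Our proof gives no explicit bound for $p$. The bound depends on $\fg$ and $g$,
and comes from spreading out finitely many modules over $\BZ[1/n]$. We have no
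result at composite levels, since the lattice of \S\ref{sec.lat} uses the
congruence (\ref{braid}) together with the good reduction of $\cC$.

The number $b(\fg)$ enters only in Steps 1 and 2 of Lemma~\ref{one}. A proof of
that lemma for all $g\geq3$ would extend Theorem~\ref{dense} to all types in
these genera, with no other change. In genus two there are no primitive
trivectors, and the central hyperelliptic involution must be added to the
commutant. This case is not treated here.

\end{document}
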